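\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{microtype}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem*{adconj}{Action Dimension Conjecture}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}

\newcommand{\gG}{\Gamma}
\newcommand{\gL}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
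\newcommand{\half}{\lfloor n/2\rfloor}

\title[Half-dimensional kernels in hyperbolic lattices]
{Half-dimensional kernels in hyperbolic lattices, higher coherence, and $L^2$-Betti numbers of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a cocompact arithmetic lattice of simplest type in $\Isom(\HH^n)$ virtually maps onto a nilpotent group with kernel of homological dimension $\half$.
This leads to a version of Scott's coherence theorem in every dimension: over any field, a subgroup of type $FP_{\half}$ is of type $FP_\infty$.
The number $\half$ is optimal in both statements.
We also prove the Action Dimension Conjecture of Davis and Okun for isometric actions on real hyperbolic spaces and their products.
In particular, the $L^2$-Betti numbers of an arbitrary discrete subgroup of $\Isom(\HH^n)$ vanish above degree $n/2$.
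\end{abstract}
\maketitle

The fundamental group of a closed hyperbolic $n$-manifold has homological dimension $n$, but it has no $L^2$-homology above degree $n/2$ \cite{dodziuk}.
We will see that the second number is the one that controls its subgroups.
Throughout, $n\geq 2$.
The \emph{homological dimension} $\hd K$ of a group $K$ is the largest $k$ such that $H_k(K;V)\neq0$ for some $\Z K$-module $V$.
For a commutative ring $F$, the number $\hd_FK$ is defined in the same way using $FK$-modules.

\begin{theorem}\label{kernel}
Let $\gG_0<\Isom(\HH^n)$ be a cocompact lattice which is arithmetic of simplest type or is generated by reflections.
Then $\gG_0$ has a finite index subgroup $\gG$ with a normal subgroup $K$ such that $\gG/K$ is torsion-free nilpotent and
\[
\hd K=\half .
\]
\end{theorem}

No nilpotent quotient has a kernel of smaller dimension, so the theorem is sharp.
The closest earlier results lower the dimension by one.
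If the top $L^2$-Betti number of a group of finite type vanishes, then a kernel of smaller dimension was found by Fisher \cite{fisherdim} for RFRS groups, and by Fisher and S\'anchez-Peralta \cite{fsp} for residually poly-$\Z$ groups.
These theorems cannot simply be iterated.
The kernel need not be of finite type, and its $L^2$-Betti numbers are not determined by those of the original group.

Our first application concerns finiteness properties.
Scott \cite{scott} proved that $3$-manifold groups are coherent, and in fact their finitely generated subgroups are of type $FP_\infty$.
This fails for hyperbolic lattices in higher dimensions, see \cite{kpv}.
It also fails for higher finiteness conditions.
Llosa Isenrich, Martelli and Py \cite{lmp} showed that cocompact arithmetic lattices of simplest type in $\Isom(\HH^{2m})$ have subgroups of type $FP_{m-1}(\Q)$ and not $FP_m(\Q)$.
This leaves the problem of deciding which degrees such subgroups can occur in.
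Over fields, the answer is as follows.

\begin{theorem}\label{coherence}
Let $\gG_0$ be as in Theorem \ref{kernel} and let $F$ be a field.
Every subgroup of $\gG_0$ of type $FP_{\half}(F)$ is of type $FP_\infty(F)$.
This is false if $\half$ is replaced by a smaller number.
\end{theorem}

For example, if $n$ is $4$ or $5$, then every finitely presented subgroup is of type $FP_\infty$ over all fields.
The idea of deducing coherence from the vanishing of $L^2$-Betti numbers comes from the work of Jaikin-Zapirain and Linton \cite{jl} on $2$-dimensional groups.
There, finiteness is improved by a single degree, at the top of a resolution.
Here it has to be carried through half of the degrees.

Our second application is to a conjecture of Davis and Okun \cite{do}.

\begin{adconj}
If a discrete group $\gL$ acts properly on a contractible $n$-manifold, then $b^{(2)}_k(\gL)=0$ for $k>n/2$.
\end{adconj}

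We settle it for all Kleinian groups.

\begin{theorem}\label{adc}
Let $\gL$ be a discrete subgroup of $\Isom(\HH^{n_1})\times\dots\times\Isom(\HH^{n_r})$, where each $n_i\geq2$.
Then
\[
b_k^{(2)}(\gL)=0\quad\text{for}\quad k>\lfloor n_1/2\rfloor+\dots+\lfloor n_r/2\rfloor .
\]
\end{theorem}

The group $\gL$ need not be finitely generated, torsion-free, or contained in a lattice.
Lattices in products of even-dimensional subspaces show that the bound is optimal.
For cocompact lattices the theorem goes back to Dodziuk \cite{dodziuk}.
For $\HH^3$ it is close to the theorem of Gaboriau and No\^us \cite{gn} on subgroups of $3$-manifold groups.
Their method, even combined with \cite{cgmt}, reaches only the top two degrees.

Theorem \ref{adc} in turn extends the rational case of Theorem \ref{coherence}, for instance to all virtually special lattices, uniform or not.

\begin{corollary}\label{rational}
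Suppose a discrete group $\gG_0<\Isom(\HH^n)$ has a finite index subgroup which is residually torsion-free nilpotent and has a finite classifying space.
Then every subgroup of $\gG_0$ of type $FP_{\half}(\Q)$ is of type $FP_\infty(\Q)$.
\end{corollary}

The proofs go as follows.
Totally geodesic hypersurfaces embed $\gG$ in a right-angled Artin group, and this gives $\gG$ a central series $\gG_j$.
We show that a finite cover of $\HH^n/\gG$ can be cut, along an arbitrarily small proportion of its hypersurfaces, into convex pieces whose fundamental groups lie in $\gG_j$.
Convex pieces have no $L^2$-homology above the middle dimension.
Since the cuts are sparse, neither does $\gG_j$.

The rest is algebra.
We compute $L^2$-homology with a skew field which is an increasing union of rings of Malcev--Neumann series, and prove that homology is already flat over one of these rings.
Modules induced from a deep enough term of the series can be resolved by modules over such rings.
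This gives both Theorem \ref{kernel} and Theorem \ref{coherence}.
For Theorem \ref{adc}, we move the cuts by a random isometry and compare them with an orbit of $\gL$.

Homological dimension over $\Z$ depends on all characteristics, and Avramidi, Okun and Schreve \cite{aos1} showed that aspherical manifolds can have mod $p$ homology growth outside the middle dimension.
We rule this out for hyperbolic manifolds by quoting a recent preprint of Chen \cite{chen}.
The statements over $\Q$, including Theorem \ref{adc} and Corollary \ref{rational}, do not depend on that preprint.

\section{Hyperplanes and right-angled Artin groups}\label{s:hyp}

Let $\gG<\Isom(\HH^n)$ be a torsion-free cocompact lattice.
Suppose $\HH^n/\gG$ contains finitely many closed, connected, embedded, cooriented, totally geodesic hypersurfaces $H_v$.
Their lifts form a locally finite family $\cH$ of cooriented hyperplanes in $\HH^n$, and distinct hyperplanes in the same $\gG$-orbit are disjoint.
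Let $A$ be the right-angled Artin group with generators $g_v$, in which $g_u$ and $g_v$ commute when $H_u$ meets $H_v$.
A generic path in $\HH^n$ has a \emph{crossing word} in $A$, with a letter $g_v^{\pm1}$ for each time it crosses a lift of $H_v$.
As an element of $A$, this depends only on the endpoints.
So a generic basepoint $o$ determines a homomorphism $\gG\to A$.

The lattices $\gG_0$ of Theorem \ref{kernel} act properly on cube complexes dual to families of geodesic hyperplanes, and these actions are virtually special.
This is due to Bergeron, Haglund and Wise, and we use it in the following form.

\begin{theorem}[\cite{bhw,hwcox,hwcomb}]\label{special}
Each $\gG_0$ as in Theorem \ref{kernel} has a torsion-free finite index subgroup $\gG$, with hypersurfaces $H_v$ as above, for which $\gG\to A$ is injective.
\end{theorem}

Such lattices exist for every $n$.
We fix $\gG$ and $\cH$, and regard $\gG$ as a subgroup of $A$.

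Consider integral power series in noncommuting variables $x_v$, subject to $x_ux_v=x_vx_u$ when $H_u$ meets $H_v$.
Let $I^j$ be the ideal of series with no terms of degree less than $j$, and let $I=I^1$.
The Magnus homomorphism $\mu(g_v)=1+x_v$ is injective on $A$ \cite{dk}.
Set
\[
\gG_j:=\{\gamma\in\gG\mid \mu(\gamma)\in1+I^j\}.
\]
Then $\gG=\gG_1\geq\gG_2\geq\cdots$ is a central series with trivial intersection, and the quotients $\gG_j/\gG_{j+1}\subset I^j/I^{j+1}$ are free abelian of finite rank.
We call a group with such a series \emph{filtered}.
Subgroups of a filtered group are filtered by intersection.

Now suppose $\cS\subset\cH$ is invariant under a finite index subgroup $\gG'<\gG$.
The \emph{chambers} of $\cS$ are the components of $\HH^n-\bigcup\cS$.
They are open and convex, and there are finitely many $\gG'$-orbits of them.
The quotient of a chamber $P$ by its stabilizer $\gG'_P$ is a classifying space for $\gG'_P$, and has the homotopy type of a finite complex.
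The \emph{density} of $\cS$ is the maximum, over $H\in\cH$, of the proportion of cosets $\gG'\gamma$ with $\gamma H\in\cS$.
It does not depend on the choice of $\gG'$.

\begin{lemma}\label{sparse}
For every $j$ and every $\eps>0$ there are a finite index normal subgroup $\gG'\vartriangleleft\gG$ and a $\gG'$-invariant family $\cS\subset\cH$ of density less than $\eps$ such that $\gG'_P<\gG_j$ for every chamber $P$.
\end{lemma}

\begin{proof}
We first express $\gG_j/\gG_{j+1}$ in terms of intersection numbers.
Let $\delta$ be the derivation which multiplies each monomial by its degree, and put $c(a)=\delta(\mu(a))\mu(a)^{-1}$ for $a\in A$.
Then
\[
c(ab)=c(a)+\mu(a)c(b)\mu(a)^{-1},\qquad c(g_v^{\pm1})=\pm x_v(1+x_v)^{-1}.
\]
For a lift $H$ of $H_v$, let $a$ be the crossing word of a path from $o$ to a point next to $H$.
Define the \emph{weight} of $H$ by $\omega(H)=\mu(a)c(g_v)\mu(a)^{-1}\in I$.
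Moving the endpoint along or across $H$ multiplies $a$ on the right by letters that commute with $g_v$, so the weight is well defined.
We have $\omega(\gamma H)=\mu(\gamma)\omega(H)\mu(\gamma)^{-1}$.
In particular, weights are $\gG_j$-invariant modulo $I^{j+1}$.

Write $\langle p,p';H\rangle$ for the intersection number of $H$ with the segment from $p$ to $p'$.
For $\gamma\in\gG_j$ and generic $p$ we get
\begin{equation}\label{weights}
j\,(\mu(\gamma)-1)\equiv c(\gamma)\equiv\sum_{H\in\cH}\langle p,\gamma p;H\rangle\,\omega(H)\pmod{I^{j+1}}.
\end{equation}
For $p=o$ this follows from the product rule for $c$.
The sum does not depend on $p$ because of the invariance of the weights.

We now induct on $j$.
For $j=1$ take $\cS=\emptyset$.
Suppose $\gG'$ and $\cS$ work for $j$ and $\eps/2$.
There are finitely many $\gG'$-orbits of pairs $(P,H)$, where $P$ is a chamber and $H\in\cH$ meets $P$.
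Since $\gG'_P<\gG_j$, the hyperplanes meeting a given $P$ have only finitely many different weights in the free abelian group $I/I^{j+1}$.
Choose an integer $q$ so that, for every $P$, these remain different modulo $q$.
Let $\gG''$ be the kernel of the conjugation action of $\gG'$ on the finite group $(I/I^{j+1})\otimes\Z/q$.
Then
\begin{equation}\label{same}
\text{$\gG''$-equivalent hyperplanes meeting the same chamber have equal weights mod $I^{j+1}$.}
\end{equation}

Let $O$ be one of the finitely many $\gG''$-orbits in $\cH$, and put $h_O(p)=\sum_{H\in O}\langle o,p;H\rangle$.
There is a homomorphism $\phi_O\colon\gG''\to\Z$ with $h_O(\gamma p)=h_O(p)+\phi_O(\gamma)$.
The hyperplanes in $O$ are disjoint, so each has a well defined height, namely the value of $h_O$ just on its negative side.
Fix an integer $T>2/\eps$.
Split $O$ into $T$ families according to the height modulo $T$, and choose the one of least density.
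Let $\cT$ be the union of the chosen families.
It has density at most $1/T$, and is invariant under a finite index normal subgroup $\gG'''\vartriangleleft\gG$ which lies in $\gG''$ and on which all $\phi_O$ vanish modulo $T$.

We claim that $\gG'''$ and $\cS\cup\cT$ work for $j+1$.
Suppose $\gamma\in\gG'''$ preserves a chamber $P'$ of $\cS\cup\cT$.
It then preserves the chamber $P\supset P'$ of $\cS$, so $\gamma\in\gG_j$.
Each $h_O$ is bounded on $P'$, so $\phi_O(\gamma)=0$.
Take $p\in P'$ in \eqref{weights}.
Only hyperplanes meeting $P$ contribute to the sum.
By \eqref{same}, those in $O$ contribute $\phi_O(\gamma)$ times a single weight.
So the sum vanishes, and $\gamma\in\gG_{j+1}$.
\end{proof}

\section{\texorpdfstring{$L^2$}{L2}-Betti numbers of the groups \texorpdfstring{$\gG_j$}{in the series}}\label{s:l2}

From now on $F$ is $\Q$ or $\Fp$.
This is enough for Theorem \ref{coherence}, since being of type $FP_k$ over a field depends only on the characteristic.

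Let $\gL$ be a filtered group.
Choosing orders on the groups $\gL_j/\gL_{j+1}$ gives a lexicographic bi-invariant order on $\gL$, in which each $\gL_j$ is convex.
The formal sums $\sum a_gg$ with $a_g\in F$ and well-ordered support form the Malcev--Neumann skew field $F(\!(\gL)\!)$ \cite{neumann}.
We set
\[
b_k^{(2)}(\gL;F):=\dim_{F(\!(\gL)\!)}H_k(\gL;F(\!(\gL)\!)).
\]
Any larger skew field gives the same number, and so does any skew subfield containing $F\gL$.
The smallest such subfield is the Hughes-free skew field of $F\gL$, so these are the $F$-$L^2$-Betti numbers used in \cite{aos2,chen}.
For $F=\Q$ they are the usual $L^2$-Betti numbers \cite{jaikin}.
If $\gL'<\gL$ has finite index, then $F(\!(\gL)\!)=F(\!(\gL')\!)\otimes_{F\gL'}F\gL$.
So passing to $\gL'$ multiplies Betti numbers, and ranks of induced maps on homology, by the index.

\begin{theorem}[Theorem 1.1, \cite{chen}]\label{chen}
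Let $M$ be a closed hyperbolic $r$-manifold with virtually RFRS fundamental group.
Then $b_k^{(2)}(\pi_1M;F)$ is zero if $k\neq r/2$, and is $|\chi(M)|$ if $k=r/2$.
\end{theorem}

For $F=\Q$ this is Dodziuk's theorem \cite{dodziuk}.
Subgroups of right-angled Artin groups are virtually RFRS \cite{agol}, so the theorem applies to all closed manifolds that appear below.

Put $D=F(\!(\gG)\!)$.
For a subgroup $\gL<\gG$ and a free $\gL$-space $U$, let $H^\gL_*(U)$ be the homology of $D\otimes_{\Z\gL}C_*(U)$.
The next lemma is proved by removing one hypersurface at a time.
This argument goes back to \cite{do,os}, and is used over arbitrary fields in \cite[Section 3]{aos1} and \cite{aos2}.

\begin{lemma}\label{pieces}
Let $Y$ be $\HH^n$ or a nonempty intersection of hyperplanes in $\cH$, and let $\gL$ have finite index in the stabilizer of $Y$ in $\gG$.
Let $\cS$ be a $\gL$-invariant family of hyperplanes of $Y$ of the form $H\cap Y$ with $H\in\cH$.
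Then
\[
H_k^\gL\bigl(Y-\textstyle\bigcup\cS\bigr)=0\quad\text{for}\quad k>\tfrac12\dim Y.
\]
\end{lemma}

\begin{proof}
The translates of $Y$ form a locally finite family, so $\gL$ acts cocompactly on $Y$ and has finitely many orbits in $\cS$.
We induct on $r=\dim Y$, and then on the number of orbits.
The case $r=0$ is trivial, and the case $\cS=\emptyset$ is Theorem \ref{chen}.

Otherwise write $\cS=\cS'\sqcup\gL Y'$, and let $\gL'$ be the stabilizer of $Y'$ in $\gL$.
The $\gL$-translates of $Y'$ are disjoint and invariantly cooriented.
So excision gives an exact sequence
\[
H_k^{\gL'}\bigl(Y'-\textstyle\bigcup\cS'\bigr)\to H_k^\gL\bigl(Y-\bigcup\cS\bigr)\to H_k^\gL\bigl(Y-\bigcup\cS'\bigr).
\]
For $k>r/2$ both outer terms vanish by induction.
\end{proof}

\begin{proposition}\label{vanish}
For every $j$ and every $k>n/2$ we have $b_k^{(2)}(\gG_j;F)=0$.
\end{proposition}

\begin{proof}
Write $K=\gG_j$.
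Triangulate $\HH^n$ invariantly under $\gG$, and let $c$ bound the number of hyperplanes in $\cH$ that meet a simplex.
It is enough to show that $H_k^K(X)\to H_k^K(\HH^n)$ is zero for each $K$-cocompact subcomplex $X$.
Let $\rho$ be the rank of this map, and let $N$ be the number of $K$-orbits of $k$-simplices in $X$.

Take $\gG'$ and $\cS$ from Lemma \ref{sparse}, and put $K'=K\cap\gG'$.
Each translate $\gamma\cS$, $\gamma\in\gG/\gG'$, also satisfies the conclusion of that lemma.
A given simplex meets at most a proportion $c\eps$ of these translates.
So, after replacing $\cS$ by a translate, at most $c\eps N[K:K']$ of the $K'$-orbits of $k$-simplices in $X$ meet $\bigcup\cS$.

Let $U=\HH^n-\bigcup\cS$.
Every chamber has the same stabilizer in $K'$ as in $\gG'$.
Therefore $H_k^{K'}(U)$ is a direct sum of groups $H_k(\gG'_P;D)$, and these vanish by Lemma \ref{pieces}.
So the cycles in $D\otimes_{\Z K'}C_k(X)$ which are supported in $U$ bound in $\HH^n$.
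They form a subspace of codimension at most $c\eps N[K:K']$ in the space of all cycles.
By multiplicativity $\rho\leq c\eps N$, and $\eps$ is arbitrary.
\end{proof}

\section{Flatness over rings of Malcev--Neumann series}\label{s:flat}

In this section $\gL$ is any filtered group.
We fix coefficient rings $F_j$ with union $F$.
Either $F_j=F$ for all $j$, or $F=\Q$ and $F_j=\Z[1/j!]$.

For $i\leq j$, let $S_{ij}$ consist of those series in $F(\!(\gL_i)\!)$ which have coefficients in $F_j$ and whose support meets each coset of $\gL_j$ in a finite set.
By Neumann's lemma on well-ordered sets \cite{neumann}, applied in $\gL_i/\gL_j$, this is a subring.
It is invariant under conjugation by $\gL$, and $S_{ij}\subset S_{i,j+1}$.

The union $S_i=\bigcup_jS_{ij}$ is a skew field (compare \cite{el}).
Indeed, let $s\neq0$ have least term $ag$.
For large $j$, the coefficient $a$ is a unit in $F_j$ and no other term of $s$ lies in $g\gL_j$.
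Then $s=ag(1-u)$, where the support of $u$ has positive image in $\gL_i/\gL_j$.
By Neumann's lemma again, $\sum_{l\geq0}u^l$ lies in $S_{ij}$.

If $S$ is $S_{ij}$ or $S_i$ and $\gL_i\leq G\leq\gL$, we write $S[G]=S\otimes_{\Z\gL_i}\Z G$ for the subring of $F(\!(\gL)\!)$ generated by $S$ and $G$.
Since $G/\gL_i$ is poly-$\Z$, the ring $S_i[G]$ is an iterated skew Laurent polynomial ring over a skew field.
So it is a Noetherian domain of finite global dimension \cite{mr}.

By a \emph{finite complex} we mean a bounded complex of finitely generated projective left modules.
A finite complex $C$ over $S_i[G]$ is described by finitely many matrices, namely idempotents and differentials.
For large $j$, the same matrices define a finite complex $C^j$ over $S_{ij}[G]$.
Chain maps and homotopy equivalences descend in the same way.

We say that $C$ is \emph{flat at level $j$} if the homology modules of $C^j$ are flat over $S_{ij}$.
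In that case
\begin{equation}\label{uct}
H_*(V\otimes_{S_{ij}}C^j)=V\otimes_{S_{ij}}H_*(C^j)
\end{equation}
for every right $S_{ij}$-module $V$.
It follows that $C$ is flat at all higher levels.
Taking $V=S_i\supset S_{ij}$, it also follows that $H_*(C^j)$ embeds in $H_*(C)$.

The following lemma is in the spirit of Hall's generic freeness lemma \cite{hall}.
Note that the rings $S_{ij}$ need not be Noetherian.

\begin{lemma}\label{flat}
Every finite complex $C$ over $S_i[G]$ is flat at some level.
\end{lemma}

\begin{proof}
The statement depends only on the homotopy type of $C$.
We induct on the Hirsch length of $G/\gL_i$.
If it is zero, then $C$ is homotopy equivalent to a free complex with zero differential, and there is nothing to prove.
Otherwise write $G=G'\rtimes\langle t\rangle$ with $\gL_i\leq G'$, and put $R=S_i[G]$ and $R'=S_i[G']$.

First suppose that $C$ is a resolution of a module $E$.
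Choose a finite presentation of $E$ whose relations involve only the powers $t^0,\dots,t^L$.
Let $E_0\subset E$ be the $R'$-span of the elements $t^le$, where $e$ is a generator and $0\leq l\leq L$.
Let $E_1=E_0\cap t^{-1}E_0$.
Both are finitely generated over the Noetherian ring $R'$, and there are injective $R'$-linear maps
\[
f\colon E_1\to E_0,\quad x\mapsto x,\qquad\qquad g\colon E_1\to t^{-1}\otimes E_0,\quad x\mapsto t^{-1}\otimes tx.
\]
The sequence
\[
0\to R\otimes_{R'}E_1\xrightarrow{\ f-g\ }R\otimes_{R'}E_0\to E\to0
\]
is exact.
Injectivity is seen from the highest power of $t$.
In the cokernel of $f-g$ we have $t^l\otimes e=1\otimes t^le$ for $0\leq l\leq L$.
So the elements $1\otimes e$ generate the cokernel and satisfy the relations of $E$, which identifies it with $E$.

Resolve $E_0$ and $E_1$ by finite complexes $P_0$ and $P_1$ over $R'$, and lift $f$ and $g$ to chain maps.
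We may replace $C$ by the mapping cone of $f-g\colon R\otimes_{R'} P_1\to R\otimes_{R'} P_0$.
By induction, there is a level $j$ at which $P_0$, $P_1$ and the cones of $f$ and $g$ are all flat.
These four complexes have homology only in degree $0$, so the same is true at level $j$.
Thus $E_0^j=H_0(P_0^j)$ and $E_1^j=H_0(P_1^j)$ are flat over $S_{ij}$, and the induced maps $f^j$ and $g^j$ are injective with flat cokernels.

It follows that $C^j$ has homology only in degree $0$, where it is the amalgam of the modules $t^l\otimes E_0^j$ along the modules $t^l\otimes E_1^j$, $l\in\Z$.
Build this amalgam from $E_0^j$ by adding one module at a time.
The successive quotients are $\coker f^j$ and $\coker g^j$, twisted by powers of $t$.
They are flat over $S_{ij}$, because conjugation by $t$ is an automorphism of this ring.
So $C$ is flat at level $j$.

For general $C$ we induct on the number of nonzero homology modules.
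Let $H_a(C)$ be the lowest one.
Then $C$ is homotopy equivalent to the cone of a map $P\to C'$ of finite complexes, where $P$ is a resolution of $H_a(C)$ shifted to start in degree $a-1$, and $C'$ carries the homology of $C$ in degrees above $a$.
Take a level $j$ at which $P$ and $C'$ are both flat.
At this level their homology still lies in different degrees, so the map is zero on homology.
Hence the cone is flat at level $j$.
\end{proof}

To get from the rings $S_{ij}$ back to the group ring, we use several of them in succession.

\begin{lemma}\label{resolve}
Let $i_0\leq i_1\leq\dots\leq i_N$, and write $S^{(l)}=S_{i_{l-1},i_l}$.
Let $W_N$ be a right $F_{i_N}\gL$-module which is induced from $\gL_{i_N}$.
Then there are exact sequences of right $F_{i_N}\gL$-modules
\[
0\to W_l\to J_l\to W_{l-1}\to0,\qquad 1\leq l\leq N,
\]
where $J_l=V_l\otimes_{S^{(l)}}S^{(l)}[\gL]$ for some right $S^{(l)}$-module $V_l$.
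\end{lemma}

\begin{proof}
Write $i=i_{l-1}$ and $j=i_l$, and suppose that $W_l$ is induced from an $F_{i_N}\gL_j$-module $V$.
Put $V_l=V\otimes_{\Z\gL_j}S_{ij}$.
Separating a series into cosets of $\gL_j$ gives maps
\[
V\otimes_{\Z\gL_j}\Z\gL_i\to V_l\to\prod_{\gL_j\backslash\gL_i}V .
\]
The composite is the inclusion of the direct sum in the product, so the first map is injective.
Inducing it from $\gL_i$ to $\gL$ embeds $W_l$ in $J_l$.
The cokernel $W_{l-1}$ is induced from $\gL_i$, so we can continue.
\end{proof}

\section{Proofs of Theorems \ref{kernel} and \ref{coherence}}\label{s:proofs}

Both theorems follow from statements about arbitrary filtered groups.

\begin{proposition}\label{drop}
Let $\gL$ be a filtered group with a finite classifying space.
Suppose that $b_k^{(2)}(\gL_i;F)=0$ for all $i$ and all $k>m$.
Then $\hd_{F_j}\gL_j\leq m$ for some $j$.
\end{proposition}

\begin{proof}
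Let $C$ be a finite free resolution of $\Z$ over $\Z\gL$, of length $N$.
The homology of $S_i[\gL]\otimes_{\Z\gL}C$ is $H_*(\gL_i;S_i)$, which vanishes above degree $m$.
Start with $i_0=1$.
Given $i=i_{l-1}$, use Lemma \ref{flat} to choose a level $i_l\geq i$ at which this complex is flat.

Put $j=i_N$.
Let $V$ be a right $F_j\gL_j$-module, and apply Lemma \ref{resolve} to the induced module $W_N$.
By \eqref{uct}, $H_k(\gL;J_l)=0$ for all $l$ and all $k>m$.
So for $k>m$, Shapiro's lemma and the long exact sequences give
\[
H_k(\gL_j;V)=H_k(\gL;W_N)\cong H_{k+1}(\gL;W_{N-1})\cong\dots\cong H_{k+N}(\gL;W_0)=0.\qedhere
\]
\end{proof}

\begin{proposition}\label{finiteness}
Let $\gL$ be a filtered group with $\cd_F\gL<\infty$, and let $m\geq1$.
Suppose that $\hd_F\gL_{i_0}\leq m$ for some $i_0$.
If $\gL$ is of type $FP_m(F)$, then it is of type $FP_\infty(F)$.
\end{proposition}

\begin{proof}
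We take $F_j=F$.
Choose a free resolution $P_*$ of $F$ over $F\gL$ with $P_0,\dots,P_m$ finitely generated, and let $Z$ be the image of $P_m\to P_{m-1}$.
The module $Z$ is finitely generated over $F\gL$, and it is flat over $F\gL_i$ for all $i\geq i_0$.
We must show that it is of type $FP_\infty$.

We claim that for each $i\geq i_0$ there is a $j\geq i$ such that $R^j\otimes Z$ has a resolution by a finite complex over $R^j=S_{ij}[\gL]$.
Here and below, tensor products are over $F\gL$.
The ring $R=S_i[\gL]$ is Noetherian, so finitely many relations of $Z$ suffice to present $R\otimes Z$.
They define a finitely presented module $Z'$ and a surjection $Z'\to Z$ which induces an isomorphism $R\otimes Z'\cong R\otimes Z$.
Extend the presentation matrix of $Z'$ to a finite complex $C$ over $R$ resolving $R\otimes Z'$, and choose a level $j$ at which $C$ is flat.
Since $H_*(C^j)$ embeds in $H_*(C)$, the complex $C^j$ resolves $R^j\otimes Z'$, and the composite
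\[
R^j\otimes Z'\to R^j\otimes Z\to R\otimes Z
\]
is injective.
The first map is onto, so it is an isomorphism.
This proves the claim.

Let $Q$ be a projective resolution of $Z$ of finite length $d$.
Fix a set $X$.
For a right $F\gL$-module $W$, let $\Theta(W)$ be the mapping cone of
\[
W^X\otimes Q\to(W\otimes Q)^X.
\]
This complex is concentrated in degrees $0,\dots,d+1$, and $\Theta$ is an exact functor.
Take $i$ and $j$ as in the claim.
Since $Z$ is flat over $F\gL_i$, the complex $R^j\otimes Q=S_{ij}\otimes_{F\gL_i}Q$ is a projective resolution of $R^j\otimes Z$.
So it is homotopy equivalent to a finite complex.
Therefore $\Theta(J)$ is acyclic for every right $R^j$-module $J$.

Use the claim repeatedly to choose $i_0\leq i_1\leq\dots\leq i_N$ with $N=d+2$, and apply Lemma \ref{resolve} to $W_N=F\gL$.
All the complexes $\Theta(J_l)$ are acyclic, so for $k\geq0$ we have
\[
H_k(\Theta(F\gL))\cong H_{k+N}(\Theta(W_0))=0.
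\]
Thus $\Tor^{F\gL}_*(-,Z)$ commutes with arbitrary products of copies of $F\gL$.
By the criterion of Bieri and Eckmann \cite{be}, this says that $Z$ is of type $FP_\infty$.
\end{proof}

We return to the lattice $\gG$ and put $m=\half$.
Let $\Delta=\gG$ if $n$ is even, and let $\Delta$ be the stabilizer of a hyperplane in $\cH$ if $n$ is odd.
In both cases $\Delta$ is the fundamental group of a closed hyperbolic $2m$-manifold.
By Theorem \ref{chen} and the Gauss--Bonnet formula, $b_m^{(2)}(\Delta;F)\neq0$.

\begin{proof}[Proof of Theorem \ref{kernel}]
Apply Propositions \ref{vanish} and \ref{drop} with $F_j=\Z[1/j!]$.
This gives an integer $q$ and a term of the series with $\hd_{\Z[1/q]}\gG_j\leq m$.
Apply them again with $F_j=\Fp$ for each prime $p$ dividing $q$.
The deepest of the finitely many terms obtained in this way is a subgroup $K$ with
\[
\hd_{\Z[1/q]}K\leq m\quad\text{and}\quad\hd_{\Fp}K\leq m\ \text{ for all }p\mid q.
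\]
For any $\Z K$-module $V$, the kernel and cokernel of $V\to V[1/q]$ are direct limits of iterated extensions of $\Fp K$-modules with $p\mid q$.
So $H_k(K;V)=0$ for $k>m$.

For the lower bound, write $K\cap\Delta=\Delta_i$ and form the skew field $S_i$ for the filtered group $\Delta$.
The skew field $D$ contains the Ore field of fractions of $S_i[\Delta]$, so it is flat over that ring.
Hence
\[
0\neq H_m(\Delta;D)=D\otimes_{S_i[\Delta]}H_m(\Delta_i;S_i),
\]
and $\hd K\geq\hd\Delta_i\geq m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coherence}]
Finiteness properties do not change on passing to finite index subgroups, so it is enough to consider subgroups $\gL<\gG$.
By Propositions \ref{vanish} and \ref{drop}, we have $\hd_F(\gL\cap\gG_j)\leq m$ for some $j$.
Now apply Proposition \ref{finiteness}.

For sharpness we argue as in \cite{lmp}.
Fisher \cite{fisherfib} proved that a virtually RFRS group of type $FP_k(F)$ virtually maps onto $\Z$ with kernel of type $FP_k(F)$ if and only if its $F$-$L^2$-Betti numbers vanish in degrees at most $k$.
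So $\Delta$ has a subgroup of type $FP_{m-1}(F)$ which is not of type $FP_m(F)$.
\end{proof}

\begin{remark}
The lower bound in Theorem \ref{kernel} holds for every normal subgroup $K$ with amenable quotient.
If $\hd K<m$, then $b_m^{(2)}(K\cap\Delta)=0$.
Vanishing of an $L^2$-Betti number passes to extensions with amenable quotient, so $b_m^{(2)}(\Delta)$ would vanish as well.
\end{remark}

\section{Proof of Theorem \ref{adc}}

We pass from a lattice to an arbitrary discrete subgroup by a version of Gaboriau's argument for approximate dimension \cite[Section 5]{gaboriau}.
Only rational coefficients are needed.

Put $G=\prod_i\Isom(\HH^{n_i})$ and $m=\sum_i\lfloor n_i/2\rfloor$.
In this section $\gG<G$ is a product of lattices as in Theorem \ref{special}.
For a set $X$, let $E(X)$ be the contractible complex whose $k$-simplices are all $(k+1)$-tuples in $X$.

\begin{lemma}\label{partition}
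Let $B\subset\gG$ be finite and let $\eps>0$.
There are a finite index subgroup $\gG'<\gG$ and a $\gG'$-invariant partition of $\gG$ such that
\begin{enumerate}
\item the stabilizer in $\gG'$ of each part has $\cd_\Q\leq m$, and
\item $\gamma B$ lies in a single part for all but a proportion $\eps$ of the cosets $\gG'\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking products of partitions, we may assume that there is only one factor.
By Propositions \ref{vanish} and \ref{drop}, $\hd_\Q\gG_j\leq m$ for some $j$.
Take $\gG'$ and $\cS$ from Lemma \ref{sparse} for this $j$, and partition the elements $\gamma\in\gG$ according to the chamber containing $\gamma o$.
The stabilizers lie in $\gG_j$ and have finite classifying spaces, so their rational cohomological and homological dimensions agree and are at most $m$.
Only finitely many hyperplanes of $\cH$ separate two points of $Bo$.
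So the second condition holds when the density of $\cS$ is small enough.
\end{proof}

Now let $\gL<G$ be discrete and let $k>m$.
For a finite set $S\subset\gL$, let $E_S\subset E(\gL)$ consist of the tuples $(\lambda_0,\lambda_1,\dots)$ with all $\lambda_a^{-1}\lambda_b\in S$.
The group $\gL$ acts freely on the simplices of $E_S$, with finitely many orbits in each degree.
Fix $S$, and let $Z$ be the Hilbert $\gL$-module of square-summable $k$-cycles in $E_S$.
For $S'\supset S$, let $Z(S')\subset Z$ consist of the cycles which are limits of boundaries in $E_{S'}$.
By the colimit formula for von Neumann dimension \cite[Theorem 6.13]{luck}, it is enough to prove
\begin{equation}\label{goal}
\sup_{S'}\dim_\gL Z(S')=\dim_\gL Z .
\end{equation}
Let $\sigma_1,\dots,\sigma_N$ represent the orbits of $k$-simplices in $E_S$, and let $\eps>0$.

Choose Borel maps $\alpha\colon G\to\gG$ and $\beta\colon G\to\gL$, equivariant under left multiplication by $\gG$ and $\gL$ respectively, with $\alpha^{-1}(1)$ relatively compact.
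Each $g\in G$ gives maps
\[
a_g\colon\gL\to\gG,\quad a_g(\lambda)=\alpha(g^{-1}\lambda),\qquad\qquad b_g\colon\gG\to\gL,\quad b_g(\gamma)=\beta(g\gamma),
\]
and hence chain maps between $E(\gL)$ and $E(\gG)$.
There is a finite set $B\subset\gG$ such that, for all $g$ and $l$, the tuple $a_g(\sigma_l)=(\gamma_0,\dots,\gamma_k)$ lies in $\gamma_0B$.
Apply Lemma \ref{partition} to $B$ and $\eps$.
Let $E'\subset E(\gG)$ be the union of the complexes $E(P)$ over the parts $P$.

Give $\Omega=G/\gG'$ its invariant probability measure.
When $g\gG'$ is uniformly distributed, so is the coset $\gG'\gamma_0$.
Therefore each $a_g(\sigma_l)$ lies in $E'$ with probability at least $1-\eps$.

The rational chain complex of $E'$ is a free $\Q\gG'$-resolution of the permutation module on the set of parts.
This module has projective dimension at most $m<k$.
So there are $\gG'$-equivariant maps $s\colon C_l(E')\to C_{l+1}(E')$, for $l=k-1$ and $l=k$, with $\partial s+s\partial=1$ in degree $k$.
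Let $p_g$ be the prism operator on $E(\gL)$, which satisfies $\partial p_g+p_g\partial=1-b_ga_g$, and put
\[
h_g=p_g+b_g\,s\,a_g .
\]
This is defined on simplices of dimension $k-1$ or $k$ which $a_g$ maps into $E'$.
It depends only on $g\gG'$, it satisfies $h_{\lambda g}(\lambda\sigma)=\lambda h_g(\sigma)$ for $\lambda\in\gL$, and
\begin{equation}\label{homotopy}
\sigma=\partial h_g\sigma+h_g\partial\sigma
\end{equation}
for every $k$-simplex $\sigma$ with $a_g(\sigma)\in E'$.

The values of $h_g$ on $\sigma_l$ and on its faces are finite rational chains, and they depend measurably on $g\gG'$.
There are only countably many such chains.
So there is a set $\Omega_l\subset\Omega$ of measure at least $1-2\eps$ on which $a_g(\sigma_l)\in E'$ and only finitely many values occur.
Call the simplex $\lambda\sigma_l$ \emph{good} for $w\in\Omega$ if $\lambda^{-1}w\in\Omega_l$.
For $w=g\gG'$, the restriction of $h_g$ to the good simplices and their faces is $\ell^2$-bounded.
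It takes values in a complex $E_{S'}\supset E_S$ which does not depend on $w$.
Let $Z_w\subset Z$ be the space of cycles supported on good simplices.
By \eqref{homotopy}, each $z\in Z_w$ equals $\partial h_gz$.
So $Z_w\subset Z(S')$.

Finally, we take dimensions over the crossed product $L^\infty(\Omega)\rtimes\gL$.
The modules $L^2(\Omega;Z)$ and $L^2(\Omega;Z(S'))$ have dimensions $\dim_\gL Z$ and $\dim_\gL Z(S')$.
The field $(Z_w)$ is the kernel of the projection of $L^2(\Omega;Z)$ to the span of the simplices which are not good.
That span has dimension at most $2\eps N$.
Hence
\[
\dim_\gL Z(S')\geq\dim_\gL Z-2\eps N .
\]
This proves \eqref{goal}, and with it Theorem \ref{adc}.\qed

\begin{proof}[Proof of Corollary \ref{rational}]
Let $\gG$ be the given finite index subgroup, filtered by the isolators $\gG_j$ of its lower central series.
Each $\gG_j$ is discrete, so Theorem \ref{adc} gives $b_k^{(2)}(\gG_j;\Q)=0$ for $k>\half$.
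By Proposition \ref{drop}, $\hd_\Q\gG_j\leq\half$ for some $j$.
Now apply Proposition \ref{finiteness} to subgroups of $\gG$.
\end{proof}

\begin{remark}
The proof of Theorem \ref{coherence} uses field coefficients in an essential way.
We do not know whether subgroups of type $FP_{\half}(\Z)$ are of type $FP_\infty(\Z)$.
We also do not know whether Theorem \ref{coherence} holds for all discrete subgroups of $\Isom(\HH^n)$, as it does when $n\leq3$.
\end{remark}

\end{document}
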